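\documentclass[10pt,a4paper]{amsart}
\usepackage[left=3.3cm,right=3.3cm,top=4cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Le}{\mathscr{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\id}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Partial regularity in the plastic zone]{Partial regularity in the plastic zone for Hencky plasticity}
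\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity inside the plastic zone for the Hencky model with the von Mises yield condition, in dimension $n\ge3$. The displacement is as smooth as the body force allows near every point where the plastic strain has positive upper density and the deviatoric stress has an approximate limit that is not a pure shear. For every pure shear on the yield surface the conclusion fails. The proof combines an excess normalised by the mean deviatoric strain with a Korn-type inequality of linear growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the Hencky model of perfect plasticity, the displacement $u\colon\Omega\to\R^n$ of a body $\Omega\subset\R^n$ under a force $f$ minimizes the functional
\begin{equation}\label{eq:functional}
\F(u,B):=\int_B\big(F(e(u))-f\cdot u\big)\id x+|E^su|(B).
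\end{equation}
Here $Eu=e(u)\Le^n+E^su$ is the Lebesgue decomposition of the symmetric gradient. For the von Mises yield condition the integrand is
\[
F(z):=\frac\kappa2(\tr z)^2+
\begin{cases}\frac12|z^D|^2,&|z^D|\le1,\\ |z^D|-\frac12,&|z^D|>1,\end{cases}
\]
where $z^D$ is the trace-free part of the symmetric matrix $z$ and $\kappa>0$. The shear modulus and the yield stress have been normalised by a choice of units. The remaining notation is collected in Section \ref{sec:pre}.

The integrand grows linearly in $z^D$ and quadratically in $\tr z$, so the natural class is
\[
U_{loc}(\Omega):=\{u\in BD_{loc}(\Omega):\dv u\in L^2_{loc}(\Omega)\}.
\]
We refer to \cite{AG80,Tem85,FS00} for the existence theory. Throughout, $\Omega$ is open, $n\ge3$ and $f\in L^\infty_{loc}(\Omega,\R^n)$.

\begin{df}
A map $u\in U_{loc}(\Omega)$ is a \emph{local minimizer} of $\F$ if $\F(u,B)\le\F(v,B)$ for every ball $B\Subset\Omega$ and every $v\in U_{loc}(\Omega)$ such that $u-v$ has compact support in $B$. With $T(z):=z/\max\{1,|z|\}$, its \emph{stress} $\sigma$ and \emph{plastic strain} $p$ are
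\[
\sigma:=F'(e(u))=\pi I+\sigma^D,\quad \pi:=\kappa\dv u,\quad \sigma^D:=T(e^D(u)),\quad p:=E^Du-\sigma^D\Le^n .
\]
\end{df}

The regularity of local minimizers is understood in the elastic zone, where $|\sigma^D|<1$. We are concerned with the plastic zone, where $p\neq0$. There $F$ is affine along deviatoric rays, and the displacement can be discontinuous. We show that, outside a set on which $p$ vanishes, only one type of stress can cause a loss of regularity.

A trace-free symmetric matrix is called a \emph{pure shear} if it equals $a\odot b$ with $a\cdot b=0$. Equivalently, its rank is at most $2$. For $n=3$ this means that its determinant vanishes. Define the open set
\[
\Omega_p:=\{x\in\Omega:\ u\text{ is }C^1\text{ near }x,\ |E^Du(x)|>1,\ \rank E^Du(x)\ge3\}.
\]
Our first result identifies its points.

\begin{thm}\label{thm:main}
Let $u$ be a local minimizer of $\F$. A point $x_0\in\Omega$ belongs to $\Omega_p$ if and only if the following two conditions hold:
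\begin{enumerate}[label=\textup{(\textbf{P\arabic*})},leftmargin=3\parindent,itemsep=.3em]
\item\label{P1} $\displaystyle\limsup_{r\to0}r^{-n}|p|(B(x_0,r))\in(0,\infty]$;
\item\label{P2} $\displaystyle\lim_{r\to0}\fint_{B(x_0,r)}|\sigma^D-S|\id x=0$ for some matrix $S$ that is not a pure shear.
\end{enumerate}
Moreover, $u\in W^{2,t}_{loc}(\Omega_p)$ for all $t<\infty$. If $f\in C^{k,\alpha}_{loc}$ with $k\ge0$ and $\alpha\in(0,1)$, then $u\in C^{k+2,\alpha}_{loc}(\Omega_p)$. If $f$ is real analytic, then so are $u$, $\sigma$ and $p$ in $\Omega_p$.
\end{thm}

No smallness of an excess and no bound on the averages of $Eu$ are assumed. The second result describes the whole plastic strain.

\begin{thm}\label{thm:structure}
Let $u$ be a local minimizer of $\F$, and let $p_{\rm sh}$ be the restriction of $p$ to $\Omega\setminus\Omega_p$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The polar $\mathrm{d}p/\mathrm{d}|p|$ is a pure shear $|p_{\rm sh}|$-almost everywhere.
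\item The map $u$ has the regularity stated in Theorem \ref{thm:main} on an open dense subset of $\Omega\setminus\operatorname{supp}p_{\rm sh}$.
\item Suppose that $\sigma\in W^{1,2}_{loc}(\Omega)$. Outside a set of Hausdorff dimension at most $n-2$, every point satisfying \ref{P1} either lies in $\Omega_p$ or is a Lebesgue point of $\sigma^D$ whose value is a pure shear of norm $1$.
\end{enumerate}
\end{thm}

The hypothesis in (c) is known to hold for the standard boundary value problems with smooth force under the safe load condition \cite{Ser87,BF93,FS00}.

The exclusion of pure shears is sharp. For every pure shear $S$ of norm $1$ there is a local minimizer with $f=0$ and $\sigma\equiv S$ that satisfies \ref{P1} everywhere and is discontinuous in every ball (Example \ref{ex:shear}). Smoothness can also fail without \ref{P1} (Example \ref{ex:interface}). We make no claim about the continuity of the stress at pure shear points, or about the size of the elastic--plastic interface. \medskip

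Let us compare this with earlier work. \textsc{Seregin} \cite{Ser87} and \textsc{Bensoussan} \& \textsc{Frehse} \cite{BF93} proved the Sobolev regularity of the stress mentioned above. \textsc{Seregin} also showed that there is an open elastic zone in which $u$ is regular and outside which $|\sigma^D|=1$ almost everywhere; see \cite{FS00}, Chapter 2. This left open the regularity in the plastic zone, and we know of no earlier partial regularity theorem there for $n\geq 3$. For the scalar model in the plane, \textsc{Babadjian} \& \textsc{Francfort} \cite{BF23} studied the plastic zone by means of characteristics.

The special role of pure shears is classical. They are the stresses at which the three-dimensional von Mises equations have real characteristics \cite{Tho52}. \textsc{Francfort}, \textsc{Giacomini} \& \textsc{Marigo} \cite{FGM15} used this algebraic restriction to exclude plastic slips. By the theorem of \textsc{De Philippis} \& \textsc{Rindler} \cite{DR16}, the polar of the singular part of $p$ is always a pure shear. Theorem \ref{thm:structure}(a) extends this conclusion to all of $p$ outside an open set where $u$ is regular.

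The general theory of linear growth does not cover \eqref{eq:functional}. The theorem of \textsc{Anzellotti} \& \textsc{Giaquinta} \cite{AG88} needs a positive definite Hessian, whereas $F''(z)$ is singular whenever $|z^D|>1$. The results of \textsc{Gmeineder} \& \textsc{Kristensen} \cite{GK19}, \textsc{Gmeineder} \cite{Gme21}, \textsc{Li} \cite{Li22} and \textsc{Irving}, \textsc{Li} \& \textsc{Rai\c{t}\u{a}} \cite{ILR26} assume strong quasiconvexity, which fails for $F$ by Example \ref{ex:shear}. \medskip

Our proof is built on two ideas that we take from \cite{Li22}. The first, which originates in \cite{GK19}, is a harmonic approximation at linear growth. Its error is measured without derivatives and is bounded by a power of the excess greater than one. The second, which originates with \textsc{Foss} \& \textsc{Mingione} \cite{FM08}, is to divide the strain by the size of its mean and to compare the normalising factors on consecutive scales. In \cite{Li22} this device compensates for the absence of a Dini condition in the subquadratic case. Here it gives estimates that are uniform as the mean strain tends to infinity, that is, in the rigid-plastic and incompressible limit. This uniformity lets us treat every point satisfying \ref{P1} and \ref{P2}.

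The main new difficulty is the Caccioppoli inequality. Near a plastic strain with direction $\nu$, the energy only controls the part of the strain orthogonal to $\nu$. The compatibility equations recover the missing component through a singular integral, which is unbounded on $L^1$ (compare \cite{Orn62}). However, the energy also bounds that component from below. We combine this one-sided bound with \textsc{Stein}'s reverse weak-type inequality \cite{Ste69} to obtain a strong estimate (Proposition \ref{prop:korn}). Related gains for constrained fields with values near a cone appear in \cite{DPR21,GRS24}. \medskip

Section \ref{sec:pre} fixes notation and proves the linear estimates. Section \ref{sec:aux} treats the integrands and the Korn-type inequality. In Section \ref{sec:eps} we prove an $\varepsilon$-regularity criterion. Section \ref{sec:points} deduces the two theorems from it and gives the examples.

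\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}
We write $\Sy$ for the symmetric $n\times n$ matrices, with inner product $z:w$ and Euclidean norm. We set $z^D:=z-\frac1n(\tr z)I$ and $a\odot b:=\frac12(a\otimes b+b\otimes a)$. Balls centred at the origin are denoted by $B_r$. For a measure or function $\mu$, the symbols $\mu_B$ and $(\mu)_{x,r}$ denote its averages on $B$ and $B(x,r)$.

For $\delta\in(0,1]$ let $\NN_\delta$ be the compact set of trace-free $\nu\in\Sy$ with $|\nu|=1$ that have at least three eigenvalues of modulus at least $\delta$. Put
\[
\PP_\delta:=\{A\in\Sy:\ |A^D|\ge1+\delta,\ A^D/|A^D|\in\NN_\delta\}.
\]
Since singular values are $1$-Lipschitz functions of the matrix,
\begin{equation}\label{eq:stable}
A\in\PP_\delta,\quad |A'-A|\le\tfrac\delta8|A^D|\quad\Longrightarrow\quad A'\in\PP_{\delta/2},\quad \tfrac12\le\frac{|A'^D|}{|A^D|}\le2 .
\end{equation}
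For $\nu\in\NN_\delta$, the map $L_\nu z:=z^D-(\nu:z)\nu$ is an orthogonal projection of $\Sy$.

We fix $s:=1+\frac1n$. Then $s<\frac n{n-1}$, and the conjugate exponent of $s$ is $n+1$. Unless stated otherwise, constants $C$ depend only on $n$, $\kappa$ and $\delta$.

\subsection{Functionals defined on measures}
Let $g\ge0$ be convex and of linear growth, with $g(0)=0$ and recession function $g^\infty$. For a Radon measure $\mu=\mu^a\Le^n+\mu^s$ we set
\[
g(\mu):=g(\mu^a)\Le^n+g^\infty\Big(\frac{\mathrm{d}\mu^s}{\mathrm{d}|\mu^s|}\Big)|\mu^s|.
\]
Jensen's inequality holds in this setting. The integral $\int_{\R^n}g(\mu)$ is weakly$^*$ lower semicontinuous and does not increase under mollification. See \cite{Tem85}, Chapter II.

\subsection{Maps of bounded deformation}
The space $BD(B)$ consists of the $u\in L^1(B,\R^n)$ for which $Eu=\frac12(Du+Du^t)$ is a bounded measure. On a ball $B$ we use the following known facts.
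\begin{itemize}
\item For $u\in BD(B)$ there is an affine map $\varrho$ with $E\varrho=0$ (a \emph{rigid motion}) such that $\|u-\varrho\|_{L^{n/(n-1)}(B)}\le C|Eu|(B)$. The embedding $BD(B)\subset L^s(B)$ is compact (\cite{Tem85}, Chapter II).
\item The polar of $E^su$ has the form $a(x)\odot b(x)$ at $|E^su|$-almost every $x$ (\cite{DR16}).
\item If $1<t<\infty$ and $g\in L^t(B)$ has mean zero, Bogovski\u{\i}'s operator gives $z\in W^{1,t}_0(B,\R^n)$ with $\dv z=g$ and $\|\nabla z\|_{L^t}\le C(n,t)\|g\|_{L^t}$. It preserves compactness of the support in $B$ and maps $C_c^\infty$ to $C_c^\infty$ (\cite{Gal11}, \S III.3).
\end{itemize}
The rank condition enters through the compatibility equations.

\begin{lem}\label{lem:compat}
For $\nu\in\NN_\delta$ there is a linear map $H_\nu\colon\Sy\to\Sy$ with $|H_\nu|\le C$ and the following property. If $E\varphi=\lambda\nu+Z$ in the sense of distributions on an open set, with $\lambda$ scalar, then
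\[
\Delta\lambda=\dv\dv(H_\nu Z).
\]
\end{lem}
\begin{proof}
Choose orthonormal coordinates in which $\nu=\operatorname{diag}(\nu_1,\dots,\nu_n)$ and $|\nu_1|,|\nu_2|,|\nu_3|\ge\delta$. The field $\xi=E\varphi$ satisfies $\partial_{ii}\xi_{jj}+\partial_{jj}\xi_{ii}=2\partial_{ij}\xi_{ij}$, with no summation. Hence, for $i\ne j$,
\[
D_{ij}:=\nu_j\partial_{ii}\lambda+\nu_i\partial_{jj}\lambda=2\partial_{ij}Z_{ij}-\partial_{ii}Z_{jj}-\partial_{jj}Z_{ii}.
\]
The identities
\[
2\nu_2\nu_3\,\partial_{11}\lambda=\nu_3D_{12}+\nu_2D_{13}-\nu_1D_{23},\qquad \nu_1\partial_{jj}\lambda=D_{1j}-\nu_j\partial_{11}\lambda\quad(j\ge2)
\]
express $\Delta\lambda$ as a combination of the $D_{ij}$ with bounded coefficients.
\end{proof}

\subsection{Estimates for elliptic systems}
The first lemma concerns the linearised system. Its constants are uniform up to the incompressible limit $\gamma=0$.

\begin{lem}\label{lem:kernel}
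Let $\nu\in\NN_\delta$ and $0\le\gamma\le1/\kappa$. There are kernels $\Gamma_1,\Gamma_2$, smooth away from the origin, with
\[
|\nabla^j\Gamma_1(x)|\le C|x|^{2-n-j},\qquad|\nabla^j\Gamma_2(x)|\le C|x|^{1-n-j}\qquad(0\le j\le3),
\]
such that $w=\Gamma_1*g_1+\Gamma_2*g_2$ whenever $w$ and $q$ are compactly supported distributions on $\R^n$ solving
\[
-\dv(L_\nu Ew)-\nabla q=g_1,\qquad\dv w-\gamma q=g_2 .
\]
\end{lem}
\begin{proof}
For $|k|=1$ the symbol is the linear map
\[
(b,c)\mapsto\big(L_\nu(b\odot k)k-ick,\ ik\cdot b-\gamma c\big)\quad\text{on }\mathbb C^n\times\mathbb C .
\]
Suppose that $(b,c)$ is in its kernel. Multiplying the first equation by $\bar b$ and using the second gives $|L_\nu(b\odot k)|^2+\gamma|c|^2=0$. Thus $k\cdot b=0$ and $b\odot k\in\mathbb C\nu$. As $\rank\nu\ge3$, we get $b=0$, and then $c=0$.

By compactness of the set of parameters $(k,\nu,\gamma)$, the inverse of the symbol is bounded on the sphere together with each of its derivatives, uniformly in $\nu$ and $\gamma$. By scaling, $\hat w=M_1\hat g_1+M_2\hat g_2$ on $\R^n\setminus\{0\}$, where $M_1$ and $M_2$ are smooth and homogeneous of degrees $-2$ and $-1$. They are locally integrable because $n\ge3$. Their inverse Fourier transforms are smooth away from the origin and homogeneous of degrees $2-n$ and $1-n$ (\cite{Hor83}, \S7.1). The bounds on these transforms depend on finitely many derivatives of $M_1$ and $M_2$ on the sphere.
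\end{proof}

We write $\mathcal M$ for the centred Hardy--Littlewood maximal operator. In the next lemma the absolute value is taken outside the average.

\begin{lem}\label{lem:maximal}
Let $\lambda\in C_c^\infty(\R^n)$ and $Y\in C_c^\infty(\R^n,\Sy)$ satisfy $\Delta\lambda=\dv\dv Y$. Set $\lambda^*(x):=\sup_{r>0}|(\lambda)_{x,r}|$. Then
\[
\int_{\R^n}\min\{1,\lambda^*\}^2\id x\le C(n)\int_{\R^n}\min\{|Y|,|Y|^2\}\id x .
\]
\end{lem}
\begin{proof}
Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\chi_r:=\mathbf 1_{B_r}/\Le^n(B_r)$. The function $\Gamma*\chi_r$ is $C^{1,1}$. It equals $\Gamma$ outside $B_r$, and its Hessian in $B_r$ is $I/(n\Le^n(B_r))$. Therefore
\[
(\lambda)_{x,r}=\frac1n(\tr Y)_{x,r}+\int_{|x-y|>r}\nabla^2\Gamma(x-y):Y(y)\id y .
\]
So $\lambda^*\le\mathcal SY$, where $\mathcal S$ is the sum of $\mathcal M$ and a maximal Calder\'on--Zygmund operator. The operator $\mathcal S$ is sublinear, of weak type $(1,1)$ and bounded on $L^2$ (\cite{Ste70}, Chapters I and II).

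Split $Y=Y_1+Y_2$ with $Y_1:=Y\mathbf 1_{\{|Y|>1\}}$. Then
\[
\int\min\{1,\mathcal SY_1\}^2\id x=\int_0^12t\,\Le^n(\{\mathcal SY_1>t\})\id t\le C\|Y_1\|_{L^1},
\]
while $\int(\mathcal SY_2)^2\id x\le C\|Y_2\|_{L^2}^2$.
\end{proof}

\section{Auxiliary results for the integrands}\label{sec:aux}

\subsection{Estimates for the reference integrand}
On any Euclidean space define
\[
V(z):=\sqrt{1+|z|^2}-1,\qquad V_s(z):=\min\{|z|^2,|z|^s\}.
\]
The function $V$ is convex and comparable to $\min\{|z|,|z|^2\}$, and $V\le V_s$. For $t>0$,
\begin{equation}\label{eq:V}
V(tz)\le\max\{t,t^2\}V(z),\qquad V(z+w)\le2V(z)+2V(w).
\end{equation}
Similarly, $V_s(tz)\le t^2V_s(z)$ for $t\ge1$, and $V_s(z+w)\le4V_s(z)+4V_s(w)$.

If $\Psi:=\fint_BV(\mu)\le1$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\fint_B|\mu|\le\sqrt{\Psi^2+2\Psi}\le\sqrt{3\Psi}.
\end{equation}
The following lemma allows us to change the normalising factor.

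\begin{lem}\label{lem:normalise}
Let $A\in\PP_\delta$, and let $\mu$ be a bounded $\Sy$-valued measure on a ball $B$. Suppose that
\[
\Psi:=\fint_BV\Big(\frac{\mu-A}{|A^D|}\Big)\le\frac{\delta^2}{192}.
\]
Then $\mu_B\in\PP_{\delta/2}$ and $\displaystyle\fint_BV\Big(\frac{\mu-\mu_B}{|\mu_B^D|}\Big)\le16\Psi$.
\end{lem}
\begin{proof}
By \eqref{eq:jensen} we have $|\mu_B-A|\le\frac\delta8|A^D|$, so \eqref{eq:stable} applies. By \eqref{eq:V} and Jensen's inequality, replacing $A$ by $\mu_B$ in the numerator costs a factor $4$. Changing the denominator costs another factor $4$.
\end{proof}

\subsection{Estimates for the shifted integrand}
For $\nu\in\NN_\delta$ and $\xi\in\Sy$ set
\[
G^D_\nu(\xi):=|\nu+\xi^D|-1-\nu:\xi,\qquad G_\nu(\xi):=G_\nu^D(\xi)+V(\tr\xi).
\]
These functions are convex and nonnegative, and they vanish at $0$. Since $G_\nu^D(\xi)\le\min\{2|\xi|,\frac12|\xi|^2\}$, we have $G_\nu\le CV$. There is no pointwise reverse inequality, because $G_\nu(t\nu)=0$ for all $t\ge-1$.

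\begin{lem}\label{lem:shifted}
Let $\nu\in\NN_\delta$, $m\ge1+\delta$ and $\xi\in\Sy$. Put $z:=m(\nu+\xi^D)$. Then
\begin{align}
(T(z)-\nu):\xi&\ge\delta\,G_\nu^D(\xi),\label{eq:monotone}\\
|T(z)-\nu|^t&\le C(t,\delta)V(\xi)\qquad(t\ge2),\label{eq:stress}\\
|T(z)-\nu-L_\nu\xi|&\le CV(\xi).\label{eq:linearise}
\end{align}
The constants do not depend on $m$.
\end{lem}
\begin{proof}
A direct computation gives
\[
(T(z)-\nu):(z-m\nu)=\begin{cases}|z|-\nu:z+m(1-\nu:z/|z|),&|z|\ge1,\\ |z-\nu|^2+(m-1)(1-\nu:z),&|z|<1.\end{cases}
\]
In both cases this is at least $\delta(|z|-\nu:z)=\delta mG_\nu^D(\xi)$. Dividing by $m$ yields \eqref{eq:monotone}.

If $|\xi|\le\delta/2$, then $|z|\ge1$ and $T(z)=(\nu+\xi^D)/|\nu+\xi^D|$. In this case \eqref{eq:stress} and \eqref{eq:linearise} follow from Taylor's formula. If $|\xi|>\delta/2$, they follow from $|T(z)-\nu|\le2$ and $1+|\xi|\le CV(\xi)$.
\end{proof}

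\subsection{Strong quasiconvexity away from pure shears}
The reverse inequality between $G_\nu$ and $V$ does hold after integration.

\begin{prop}\label{prop:korn}
For every $\nu\in\NN_\delta$ and every compactly supported $\varphi\in BD(\R^n)$,
\begin{equation}\label{eq:korn}
\int_{\R^n}V(E\varphi)\le C\int_{\R^n}G_\nu(E\varphi).
\end{equation}
\end{prop}
\begin{proof}
Mollification does not increase the right-hand side, and the left-hand side is lower semicontinuous. So we may assume that $\varphi\in C_c^\infty$. Write
\[
\xi:=E\varphi,\qquad\lambda:=\nu:\xi,\qquad Z:=\xi-\lambda\nu,\qquad g:=G_\nu(\xi).
\]
Then $Z^D:\nu=0$ and
\begin{equation}\label{eq:gform}
g=\sqrt{(1+\lambda)^2+|Z^D|^2}-(1+\lambda)+V(\tr Z).
\end{equation}

\emph{Step 1: moderate values of $\lambda$.} Lemmas \ref{lem:compat} and \ref{lem:maximal} give
\begin{equation}\label{eq:moderate}
\int\min\{1,\lambda^*\}^2\id x\le C\int V(Z)\id x .
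\end{equation}
Since $|\lambda|\le\lambda^*$, this controls $\int_{\{|\lambda|\le t_0\}}V(\lambda)\id x$ for any fixed $t_0\geq 1$.

\emph{Step 2: large values of $\lambda$.} Let $\lambda_-:=\max\{-\lambda,0\}$. From \eqref{eq:gform} we get $g\ge|1+\lambda|-(1+\lambda)\ge2\lambda_--2$. Thus $|\lambda|=\lambda+2\lambda_-\le\lambda+2+g$, and averaging over balls gives
\begin{equation}\label{eq:onesided}
\mathcal M\lambda\le\lambda^*+2+\mathcal Mg .
\end{equation}
Take the Calder\'on--Zygmund decomposition of $|\lambda|$ at height $t_0$. It consists of disjoint cubes $Q_i$ such that
\[
t_0<\fint_{Q_i}|\lambda|\id x\le2^nt_0,\qquad|\lambda|\le t_0\ \text{ a.e. outside }\textstyle\bigcup_iQ_i .
\]
On each $Q_i$ we have $\mathcal M\lambda\ge c(n)t_0$. Fix $t_0=t_0(n)\ge1$ with $c(n)t_0\ge5$. By \eqref{eq:onesided}, the cubes then lie in $\{\lambda^*\ge1\}\cup\{\mathcal Mg>1\}$. Using \eqref{eq:moderate} and the weak type inequality for $\mathcal M$, we find
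\[
\int_{\{|\lambda|>t_0\}}|\lambda|\id x\le2^nt_0\sum_i\Le^n(Q_i)\le C\int(V(Z)+g)\id x .
\]
Together with Step 1 this proves
\begin{equation}\label{eq:lambda}
\int V(\lambda)\id x\le C_1\int(V(Z)+g)\id x,\qquad C_1=C_1(n,\delta)\geq 1.
\end{equation}

\emph{Step 3: absorption.} Let $\theta\in(0,1)$. Where $|Z^D|\le\theta|\lambda|$ we have $V(Z^D)\le\theta V(\lambda)$. Elsewhere \eqref{eq:gform} gives
\[
g\ge\frac{|Z^D|^2}{2(1+|\lambda|+|Z^D|)}\ge\frac\theta4\,\frac{|Z^D|^2}{1+|Z^D|}\ge\frac\theta4V(Z^D).
\]
As $V(Z)\le2V(Z^D)+2V(\tr Z)$, we have everywhere
\[
V(Z)\le2\theta V(\lambda)+10\,\theta^{-1}g .
\]
Choose $\theta=1/(4C_1)$ and insert this into \eqref{eq:lambda}. All the integrals are finite, so we obtain $\int V(\lambda)\id x\le C\int g\id x$. The same bound for $\int V(Z)\id x$ follows, and hence \eqref{eq:korn}.
\end{proof}

\section{Partial regularity for $Eu$}\label{sec:eps}

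From now on $u$ is a local minimizer. For $B(x,r)\Subset\Omega$ set
\[
\omega(x,r):=r^2\|f\|^2_{L^\infty(B(x,r))}.
\]
The rescaled map $y\mapsto u(x+ry)/r$ is a local minimizer for the force $rf(x+ry)$. Most statements are therefore given on $B_1\Subset\Omega$, with $\omega:=\omega(0,1)$.

\subsection{Euler--Lagrange equation}
Smooth variations of $u$ give
\begin{equation}\label{eq:EL}
\dv\sigma+f=0 .
\end{equation}
We need two consequences of minimality. The second is a local form of the stress--strain duality of \cite{KT83}. We include the short proofs.

\begin{lem}\label{lem:pressure}
For $1<t<\infty$ and every constant $S\in\Sy$,
\[
\|\pi-\pi_{B_1}\|_{L^t(B_1)}\le C(n,t)\big(\|\sigma^D-S\|_{L^t(B_1)}+\sqrt\omega\big).
\]
In particular, $\sigma\in L^t_{loc}(\Omega)$ for all $t<\infty$.
\end{lem}
\begin{proof}
Let $g\in C_c^\infty(B_1)$ have mean zero, and let $z$ be Bogovski\u{\i}'s solution of $\dv z=g$. By \eqref{eq:EL},
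\[
\int\pi g\id x=\int f\cdot z\id x-\int(\sigma^D-S):Ez\id x .
\]
The claim follows by duality.
\end{proof}

\begin{lem}\label{lem:identity}
Let $\eta\in C_c^\infty(B_1)$, let $a$ be affine, and let $\sigma_0\in\Sy$ be constant. Then
\begin{multline}\label{eq:identity}
\int\eta\,(\sigma-\sigma_0):e(u-a)\id x+\int\eta\,\big(|E^su|-\sigma_0^D:E^su\big)\\
=\int\eta f\cdot(u-a)\id x-\int(\sigma-\sigma_0):\big(\nabla\eta\odot(u-a)\big)\id x .
\end{multline}
\end{lem}
\begin{proof}
The function $\dv(\eta u)\in L^{n/(n-1)}(B_1)$ has mean zero and compact support. Choose a compactly supported $z\in W^{1,n/(n-1)}(B_1,\R^n)$ with $\dv z=\dv(\eta u)$. Then $\psi:=\eta u-z$ is divergence free, so $u+t\psi$ is a competitor. The singular part of its strain is $(1+t\eta)E^su$. Differentiating $\F(u+t\psi,B_1)$ at $t=0$ gives
\[
\int\sigma:\big(\eta\,e(u)+\nabla\eta\odot u-Ez\big)\id x+\int\eta\,|E^su|=\int f\cdot(\eta u-z)\id x .
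\]
Here we replaced $\sigma^D$ by $\sigma$, since $\tr e(\psi)=0$. Each term is integrable by Lemma \ref{lem:pressure}. By \eqref{eq:EL} and density, the two terms containing $z$ cancel. This is \eqref{eq:identity} for $a=0$ and $\sigma_0=0$.

For the general case, subtract \eqref{eq:EL} tested with $\eta a$, and subtract the identity $\int\sigma_0:E(\eta(u-a))=0$. Recall that $E^su$ is trace free.
\end{proof}

\subsection{Caccioppoli-type inequality}
The next inequality needs no smallness of the strain, and its constant does not depend on the size of $Ea$.

\begin{prop}\label{prop:caccio}
Suppose that $\omega\le1$ and that $a$ is affine with $Ea\in\PP_\delta$. Set $m:=|E^Da|$ and $w:=(u-a)/m$. Then
\begin{equation}\label{eq:caccio}
\fint_{B_{1/2}}V(Ew)\le\frac18\fint_{B_1}V(Ew)+C\fint_{B_1}V_s(w)\id x+C\omega .
\end{equation}
\end{prop}
\begin{proof}
Write $E^Da=m\nu$. Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Put
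\[
\pi_0:=\frac{\int\eta\pi\id x}{\int\eta\id x},\qquad\sigma_0:=\nu+\pi_0I .
\]
We divide \eqref{eq:identity} by $m$ and estimate its left-hand side from below.

Since $e^D(u)=m(\nu+e^D(w))$, inequality \eqref{eq:monotone} shows that the deviatoric and singular terms together are at least $\delta\int\eta\,G_\nu^D(Ew)$. For the volumetric term, write
\[
\dv w=\frac{\pi-\pi_0}{\kappa m}+c_0,\qquad c_0:=\frac{\int\eta\dv w\id x}{\int\eta\id x}=-\frac{\int\nabla\eta\cdot w\id x}{\int\eta\id x}.
\]
By the choice of $\pi_0$, this term equals $(\kappa m)^{-1}\int\eta(\pi-\pi_0)^2\id x$. On the other hand, \eqref{eq:V}, Jensen's inequality and $m\ge1$ give
\[
\int\eta\,V(\dv w)\id x\le\frac1\kappa\cdot\frac1{\kappa m}\int\eta(\pi-\pi_0)^2\id x+C\int_{B_1}V(w)\id x .
\]
With $\alpha:=|\sigma-\sigma_0|+\sqrt\omega$, we conclude that
\begin{equation}\label{eq:weakcaccio}
\int\eta\,G_\nu(Ew)\le C\int_{B_1}\big(\alpha|w|+V(w)\big)\id x .
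\end{equation}

Now apply Proposition \ref{prop:korn} to $\frac12\eta w$. By convexity,
\[
G_\nu\big(\tfrac12\eta Ew+\tfrac12\nabla\eta\odot w\big)\le\tfrac12\eta\,G_\nu(Ew)+CV(w)\Le^n .
\]
Hence $\int_{B_{1/2}}V(Ew)$ is also bounded by the right-hand side of \eqref{eq:weakcaccio}.

It remains to estimate $\alpha|w|$. Young's inequality, applied separately on $\{|w|\le1\}$ and $\{|w|>1\}$, gives for every $\theta>0$
\[
\alpha|w|\le\theta(\alpha^2+\alpha^{n+1})+C(\theta,n)V_s(w).
\]
We have $|\pi_0-\pi_{B_1}|\le C\|\pi-\pi_{B_1}\|_{L^1(B_1)}$. Thus Lemma \ref{lem:pressure}, \eqref{eq:stress} and $\omega\le1$ imply
\[
\int_{B_1}(\alpha^2+\alpha^{n+1})\id x\le C\int_{B_1}V(Ew)+C\omega .
\]
A sufficiently small $\theta=\theta(n,\kappa,\delta)$ yields \eqref{eq:caccio}.
\end{proof}

We shall use the inequality in the following iterated form.

\begin{cor}\label{cor:caccio}
In the setting of Proposition \ref{prop:caccio}, put $\Psi(\rho):=\fint_{B_\rho}V(Ew)$. Suppose that
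\[
|w(y)|\le\Lambda|y|^2+|v(y)|\quad\text{for a.e. }y\in B_{1/2}
\]
for some $\Lambda\ge0$ and $v\in L^s(B_{1/2})$. Then, for $\tau=2^{-J}$ with $J\in\mathbb N$, $J\geq 1$,
\[
\Psi(\tau)\le C\tau^2\big(\Psi(1)+\Lambda^2\big)+C\tau^{-n-2}\Big(\int_{B_{1/2}}V_s(v)\id x+\omega\Big).
\]
\end{cor}
\begin{proof}
Let $X$ denote the last bracket. For $\rho\le\frac12$, the rescaled form of \eqref{eq:caccio} gives
\[
\Psi(\rho/2)\le\tfrac18\Psi(\rho)+C\Lambda^2\rho^2+C\rho^{-n-2}X .
\]
Iterate this over $\rho=2^{-1},\dots,2^{1-J}$, starting from $\Psi(\frac12)\le2^n\Psi(1)$. The result follows because $\sum_{i<J}8^{i-J}4^{-i}\le4^{-J}$.
\end{proof}

\subsection{Harmonic approximation}
Whenever $(E^Du)_{x,r}\ne0$, define the \emph{normalised excess}
\[
\E(x,r):=\fint_{B(x,r)}V\Big(\frac{Eu-(Eu)_{x,r}}{|(E^Du)_{x,r}|}\Big).
\]
The essential feature of the next estimate is the exponent $s>1$, as in Proposition 4.4 of \cite{Li22}. We obtain it from the fundamental solution.

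\begin{prop}\label{prop:harmonic}
Suppose that $A:=(Eu)_{B_1}\in\PP_\delta$, and that $\E:=\E(0,1)$ satisfies $\E+\omega\le1$. Set $m:=|A^D|$. There is an affine map $a$ with $Ea=A$ such that $(u-a)/m=h+v$ on $B_{1/2}$, where
\[
\|h\|^2_{C^2(B_{1/2})}\le C(\E+\omega),\qquad\int_{B_{1/2}}V_s(v)\id x\le C(\E^s+\omega).
\]
\end{prop}
\begin{proof}
Write $A^D=m\nu$, $w:=(u-a)/m$ and $q:=\pi-\pi_{B_1}$. Choose the rigid part of $a$ so that $\|w\|_{L^1(B_1)}\le C|Ew|(B_1)$. By \eqref{eq:jensen}, \eqref{eq:stress} and Lemma \ref{lem:pressure},
\begin{equation}\label{eq:lower}
\|w\|_{L^1(B_1)}+\|\sigma^D-\nu\|_{L^1(B_1)}+\|q\|_{L^1(B_1)}\le C\sqrt{\E+\omega}.
\end{equation}
By \eqref{eq:linearise}, the measure $R:=L_\nu Ew-(\sigma^D-\nu)\Le^n$ satisfies $|R|(B_1)\le C\E$. With $\gamma:=(\kappa m)^{-1}$, equation \eqref{eq:EL} and the definition of $\pi$ become
\[
-\dv(L_\nu Ew)-\nabla q=f-\dv R,\qquad\dv w-\gamma q=0 .
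\]

Let $\zeta\in C_c^\infty(B_1)$ be a fixed cut-off function equal to $1$ on $B_{3/4}$. The pair $(\zeta w,\zeta q)$ solves the system of Lemma \ref{lem:kernel} with
\[
g_1=\zeta f-\dv(\zeta R)+g_0,\qquad g_2=\nabla\zeta\cdot w,
\]
where
\[
g_0:=-(\sigma^D-\nu)\nabla\zeta-q\nabla\zeta-\dv L_\nu(\nabla\zeta\odot w).
\]
Define
\[
h:=\Gamma_1*g_0+\Gamma_2*g_2,\qquad v:=\Gamma_1*(\zeta f)-\Gamma_1*\dv(\zeta R).
\]
Then $w=h+v$ on $B_{1/2}$. Since $g_0$ and $g_2$ vanish on $B_{3/4}$, the estimate for $h$ follows from \eqref{eq:lower} and the kernel bounds.

The first term of $v$ is bounded by $C\sqrt\omega$ on $B_1$. The second has $L^s(B_1)$ norm at most $C|R|(B_1)\le C\E$, because $\nabla\Gamma_1\in L^s(B_2)$. We conclude by using $V_s(z)\le|z|^2$ for the first term and $V_s(z)\le|z|^s$ for the second.
\end{proof}

\subsection{Excess decay estimate}

\begin{prop}\label{prop:decay}
There is $C_*=C_*(n,\kappa,\delta)\ge1$ with the following property. For every $\tau=2^{-J}$, $J\ge1$, there is $\varepsilon_1=\varepsilon_1(n,\kappa,\delta,\tau)>0$ such that, if $B(x,r)\Subset\Omega$,
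\[
(Eu)_{x,r}\in\PP_\delta\quad\text{and}\quad\E(x,r)+\omega(x,r)\le\varepsilon_1,
\]
then $(E^Du)_{x,\tau r}\neq0$ and
\[
\E(x,\tau r)\le C_*\tau^2\E(x,r)+C_*\tau^{-n-2}\big(\E(x,r)^s+\omega(x,r)\big).
\]
\end{prop}
\begin{proof}
Rescale to $B_1$ and use the notation of Proposition \ref{prop:harmonic}. Let $\ell$ be the first-order Taylor polynomial of $h$ at $0$, and put $a_0:=a+m\ell$. Then $|Ea_0-A|\le Cm\sqrt{\varepsilon_1}$. If $\varepsilon_1$ is small, \eqref{eq:stable} shows that $Ea_0\in\PP_{\delta/2}$ and that $m_0:=|E^Da_0|$ lies in $[m/2,2m]$.

Consequently, $w_0:=(u-a_0)/m_0$ satisfies
\[
\fint_{B_1}V(Ew_0)\le C(\E+\omega),\qquad|w_0(y)|\le C\sqrt{\E+\omega}\,|y|^2+2|v(y)|\quad\text{on }B_{1/2}.
\]
Corollary \ref{cor:caccio}, with $\delta/2$ in place of $\delta$, gives
\[
\fint_{B_\tau}V(Ew_0)\le C\tau^2\E+C\tau^{-n-2}(\E^s+\omega).
\]
Reduce $\varepsilon_1$, depending on $\tau$, so that the right-hand side is at most $(\delta/2)^2/192$. Lemma \ref{lem:normalise} then completes the proof.
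\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:epsreg}
There is $\varepsilon_0=\varepsilon_0(n,\kappa,\delta)>0$ such that the following holds. If $B(x_0,r)\Subset\Omega$, $A\in\PP_\delta$ and
\[
\fint_{B(x_0,r)}V\Big(\frac{Eu-A}{|A^D|}\Big)+\omega(x_0,r)\le\varepsilon_0,
\]
then $B(x_0,r/2)\subset\Omega_p$.
\end{prop}
\begin{proof}
We use Proposition \ref{prop:decay} with $\delta/4$ in place of $\delta$. Fix a dyadic $\tau$ with $C_*\tau\le\frac14$, and set $M:=\max\{2^{n+4},2C_*\tau^{-n-3}\}$. Then choose $\varepsilon_0$ so small that
\begin{gather*}
2^n\varepsilon_0\le\frac{\delta^2}{192},\qquad(M+1)\varepsilon_0\le\min\{1,\varepsilon_1\},\\
C_*\tau^{-n-2}(M\varepsilon_0)^{s-1}\le\frac\tau4,\qquad\frac{2\tau^{-n}\sqrt{3M\varepsilon_0}}{1-\sqrt\tau}\le\frac\delta{16}.
\end{gather*}

Fix $x\in B(x_0,r/2)$, and write
\[
r_k:=\tau^kr/2,\qquad A_k:=(Eu)_{x,r_k},\qquad m_k:=|A_k^D|,\qquad\E_k:=\E(x,r_k).
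\]
Lemma \ref{lem:normalise} gives $A_0\in\PP_{\delta/2}$ and $\E_0\le M\varepsilon_0$. Also $\omega(x,r_k)\le\tau^{2k}\varepsilon_0$. We claim that for every $k\ge0$
\begin{equation}\label{eq:induction}\tag{$\mathbf I_k$}
|A_k-A_0|\le\tfrac\delta{16}m_0,\qquad\E_k\le\tau^kM\varepsilon_0 .
\end{equation}

Assume this for the indices $0,\dots,k$. By \eqref{eq:stable}, we have $A_i\in\PP_{\delta/4}$ and $m_i\le2m_0$ for $i\le k$. Proposition \ref{prop:decay} and the choice of constants give
\[
\E_{k+1}\le\Big(\frac\tau4+\frac\tau4\Big)\E_k+C_*\tau^{-n-2}\tau^{2k}\varepsilon_0\le\tau^{k+1}M\varepsilon_0 .
\]
By \eqref{eq:jensen},
\[
|A_{k+1}-A_0|\le\sum_{i=0}^k\tau^{-n}m_i\sqrt{3\E_i}\le\frac\delta{16}m_0 .
\]
This proves the claim.

The numbers $m_0$ and $|A_0|$ are bounded uniformly in $x$. By \eqref{eq:induction} and \eqref{eq:jensen}, there is a constant $C'$ independent of $x$ such that
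\[
\fint_{B(x,\rho)}|Eu|\le C',\qquad\fint_{B(x,\rho)}|Eu-(Eu)_{x,\rho}|\le C'(\rho/r)^{1/2}\qquad(0<\rho\le r/2).
\]
The first bound shows that $Eu$ is a bounded function on $B(x_0,r/2)$. The second and Campanato's theorem show that it is locally $C^{0,1/2}$ there. Its values are the limits of the $A_k$, so they lie in the closed set $\PP_{\delta/4}$. Finally, the identity
\begin{equation}\label{eq:laplace}
\Delta u=2\dv Eu-\nabla\tr Eu
\end{equation}
and the Schauder estimates give $u\in C^{1,1/2}_{loc}(B(x_0,r/2))$.
\end{proof}

\subsection{Improvement of regularity}\label{subsec:improve}
The integrand $F$ is real analytic on $\{|z^D|>1\}$. There, with $\nu=z^D/|z^D|$,
\[
F''(z)[\xi,\xi]=\kappa(\tr\xi)^2+|z^D|^{-1}|L_\nu\xi|^2 .
\]
This vanishes only for $\xi\in\R\nu$. If $\rank\nu\ge3$, it is therefore positive on every nonzero $\xi=a\odot b$. So on $\Omega_p$ the $C^1$ map $u$ solves the system $\dv F'(Eu)=-f$, which satisfies the strong Legendre--Hadamard condition locally uniformly along $u$.

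The difference quotients of $u$ solve linear Legendre--Hadamard systems with equicontinuous coefficients. Their right-hand sides are derivatives of locally uniformly bounded functions. The interior $L^t$ estimates give $u\in W^{2,t}_{loc}(\Omega_p)$ for all $t<\infty$, and the Schauder estimates give the $C^{k+2,\alpha}$ statement (\cite{GM12}, Chapters 5 and 7). Analyticity follows from \cite{Mor66}, \S6.7. This proves the regularity assertions of Theorem \ref{thm:main}.

\section{Regular points of the plastic zone}\label{sec:points}

\subsection{Blow-up at a plastic point}
We now verify the hypothesis of Proposition \ref{prop:epsreg} from \ref{P1} and \ref{P2}. The density of $p$ may be infinite, so it is essential that $\varepsilon_0$ does not depend on $|A|$.

\begin{prop}\label{prop:blowup}
Suppose that $x_0$ satisfies \ref{P1} and that $\fint_{B(x_0,r)}|\sigma^D-S|\id x\to0$ as $r\to0$. Then $|S|=1$. If $S$ is not a pure shear, then $x_0\in\Omega_p$.
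\end{prop}
\begin{proof}
Assume that $x_0=0$. Clearly $\tr S=0$ and $|S|\le1$.

\emph{Step 1: choice of scales.} Put $\Theta(r):=|p|(B_r)/\Le^n(B_r)$. There are $\delta_0>0$ and $r_j\to0$ such that
\begin{equation}\label{eq:scales}
\Theta_j:=\Theta(r_j/4)\ge\delta_0,\qquad\Theta(r_j)\le2\Theta_j .
\end{equation}
Indeed, if $\limsup_{r\to0}\Theta(r)$ is finite, choose $r_j/4$ to realise it. Otherwise the sequence $\Theta(4^{-i})$ is unbounded, and $\Theta(4^{-i-1})\ge\max\{1,\Theta(4^{-i})\}$ for infinitely many $i$.

Let $u_j(y):=u(r_jy)/r_j$, with stress $\sigma_j=\pi_jI+\sigma_j^D$ and plastic strain $p_j$. The rescaled forces tend to zero uniformly on $B_1$. Set $\bar\pi_j:=(\pi_j)_{B_1}$ and $\bar\sigma_j:=S+\bar\pi_jI$. Since $|\sigma_j^D|\le1$, the hypothesis and Lemma \ref{lem:pressure} give
\begin{equation}\label{eq:stressconv}
\|\sigma_j-\bar\sigma_j\|_{L^n(B_1)}\to0 .
\end{equation}
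Put $m_j:=1+\Theta_j$. Take affine maps $a_j$ with $Ea_j=m_jS+\frac{\bar\pi_j}{n\kappa}I$, and set $w_j:=(u_j-a_j)/m_j$. Then
\begin{equation}\label{eq:Ewj}
m_jEw_j=p_j+\Big(\sigma_j^D-S+\frac{\pi_j-\bar\pi_j}{n\kappa}I-\Theta_jS\Big)\Le^n .
\end{equation}
By \eqref{eq:scales}, the sequence $|Ew_j|(B_1)$ is bounded. We choose the rigid parts of $a_j$ so that $w_j$ is bounded in $L^{n/(n-1)}(B_1)$.

\emph{Step 2: the direction of the plastic strain.} Apply \eqref{eq:identity} to $u_j$, $a_j$ and $\bar\sigma_j$, with a fixed $\eta\ge0$ equal to $1$ on $B_{3/4}$, and divide by $m_j$. The right-hand side tends to zero by \eqref{eq:stressconv} and H\"older's inequality.

The absolutely continuous part $p_j^a$ of $p_j$ satisfies $\sigma_j^D:p_j^a=|p_j^a|$, and the singular part is $E^su_j$. By \eqref{eq:Ewj}, the left-hand side therefore equals
\[
\frac1{m_j}\int\eta\,(|p_j|-S:p_j)+\frac1{m_j}\int\eta\Big(|\sigma_j^D-S|^2+\frac{(\pi_j-\bar\pi_j)^2}\kappa-\Theta_j(\sigma_j^D-S):S\Big)\id x .
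\]
The second term tends to zero. The measure $|p_j|-S:p_j$ is nonnegative, and $\Theta_j/m_j\ge\delta_0/(1+\delta_0)$. Hence
\begin{equation}\label{eq:align}
\frac1{\Theta_j}\int_{B_{3/4}}(|p_j|-S:p_j)\to0 .
\end{equation}
Since $|p_j|(B_{1/4})=\Theta_j\Le^n(B_{1/4})$, this forces $|S|=1$.

\emph{Step 3: the limit.} Suppose now that $\rank S\ge3$. Fix $\delta\in(0,1]$ with $\delta\le\delta_0$ and $S\in\NN_\delta$. Then $Ea_j\in\PP_\delta$ and $|E^Da_j|=m_j$ for every $j$.

Along a subsequence, $w_j\to w$ in $L^s(B_1)$ and $\Theta_j/m_j\to\vartheta\in(0,1]$. We may also assume that $p_j/\Theta_j$ and $|p_j|/\Theta_j$ converge weakly$^*$ in $B_{3/4}$ to measures $\bar p$ and $\lambda$. By \eqref{eq:align}, $|\bar p|\le\lambda=S:\bar p$, and so $\bar p=\lambda S$. Passing to the limit in \eqref{eq:Ewj} gives
\[
Ew=\vartheta(\lambda-1)S\quad\text{in }B_{3/4}.
\]
By Lemma \ref{lem:compat} with $Z=0$, $\lambda$ is a harmonic function. In particular it does not charge $\partial B_{1/4}$, so
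\[
\lambda(0)=\fint_{B_{1/4}}\lambda\id x=\lim_{j\to\infty}\frac{|p_j|(B_{1/4})}{\Theta_j\Le^n(B_{1/4})}=1 .
\]
By \eqref{eq:laplace}, $w$ is smooth in $B_{3/4}$, and we have just shown that $Ew(0)=0$. The first-order Taylor polynomial of $w$ at $0$ is thus a rigid motion. We add $m_j$ times this polynomial to $a_j$, which leaves $Ea_j$ unchanged. After this change, $|w(y)|\le\Lambda|y|^2$ on $B_{1/2}$ for some $\Lambda<\infty$.

\emph{Step 4: smallness of the excess.} Apply Corollary \ref{cor:caccio} to $w_j$, with $v=w_j-w$. Since $\int V_s(w_j-w)\le\int|w_j-w|^s\to0$, we get for each dyadic $\tau\le\frac12$
\[
\limsup_{j\to\infty}\fint_{B_\tau}V(Ew_j)\le C\tau^2\Big(\sup_j\fint_{B_1}V(Ew_j)+\Lambda^2\Big).
\]
Choose $\tau$ so that the right-hand side is less than $\varepsilon_0/2$. For large $j$, the hypothesis of Proposition \ref{prop:epsreg} then holds for $u$ on $B_{\tau r_j}$, with $A=Ea_j$. Hence $0\in\Omega_p$.
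\end{proof}

\subsection{Final conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On $\Omega_p$ the fields $\sigma^D=E^Du/|E^Du|$ and $p=(|E^Du|-1)\sigma^D$ are continuous. So \ref{P1} and \ref{P2} hold at each of its points. The converse is Proposition \ref{prop:blowup}. The regularity on $\Omega_p$ was proved in Subsection \ref{subsec:improve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
(a) The singular part of $p$ is $E^su$. Its polar is trace free and of the form $a\odot b$ by \cite{DR16}, so it is a pure shear. With respect to the absolutely continuous part of $p$, almost every $x$ is a Lebesgue point of both $\sigma^D$ and $p^a$, with $p^a(x)\ne0$ and polar $\sigma^D(x)$. Such a point satisfies \ref{P1}. If it is not in $\Omega_p$, then $\sigma^D(x)$ is a pure shear by Theorem \ref{thm:main}.

(b) The measure $p$ vanishes on the open set $\Omega':=\Omega\setminus(\overline{\Omega_p}\cup\operatorname{supp}p_{\rm sh})$. There $u$ solves the Lam\'e system $\dv(E^Du+\kappa(\dv u)I)=-f$, and so it has the stated regularity. The open set $\Omega_p\cup\Omega'$ is dense in $\Omega\setminus\operatorname{supp}p_{\rm sh}$.

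(c) The points that are not Lebesgue points of a $W^{1,2}_{loc}$ function form a set of Hausdorff dimension at most $n-2$ (\cite{EG92}, \S4.7 and \S4.8). At all other points Proposition \ref{prop:blowup} applies.
\end{proof}

\subsection{Sharpness}

\begin{ex}\label{ex:shear}
Let $S=a\odot b$ with $a\cdot b=0$ and $|S|=1$, and let $f=0$. Choose a bounded nondecreasing function $g\colon\R\to\R$ with a dense set of jumps, and set
\[
u(x):=\big(2\,a\cdot x+g(a\cdot x)\big)b .
\]
Then $Eu=(2\Le^n+\mu)S$ for a nonnegative measure $\mu$. Hence $\sigma\equiv S$ and $|p|\ge\Le^n$.

For all $z\in\Sy$ we have $F(z)\ge S:z-\frac12$ and $|z|\ge S:z$. Equality holds for $e(u)$ in the first inequality and for the polar of $E^su$ in the second. Since $\int S:E(v-u)=0$ for every competitor $v$, the map $u$ is a local minimizer. It has jumps in every ball.
\end{ex}

\begin{ex}\label{ex:interface}
Let $\Omega=\{x_1>0\}$, $f=-e_1$ and $d:=\sqrt{1-1/n}$. Put $u(x):=g(x_1)e_1$, where $g'>0$ is determined by
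\[
\kappa g'+d^2\min\{g',1/d\}=x_1 .
\]
Then $\sigma^D=\min\{g',1/d\}\,(e_1\otimes e_1-\frac1nI)$ has rank $n$. The stress is diagonal and depends only on $x_1$, with $\sigma_{11}=x_1$. Thus $\sigma$ is Lipschitz and \eqref{eq:EL} holds, so $u$ is a local minimizer by convexity.

On the hyperplane $\{g'=1/d\}$, condition \ref{P2} holds and \ref{P1} fails. The function $g''$ jumps there, so $u$ is not $C^2$.
\end{ex}

\end{document}
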